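\documentclass{article}
\usepackage{latexsym,amsfonts,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\RN}{\mathbb R^N}
\newcommand{\HH}{\mathbb H}
\newcommand{\UU}{\mathbf U}
\newcommand{\VV}{\mathbf V}
\newcommand{\iy}{\infty}
\newcommand{\al}{\alpha}
\newcommand{\bb}{\beta}
\newcommand{\e}{\varepsilon}
\newcommand{\sg}{\sigma}
\newcommand{\vp}{\varphi}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Least Energy Entire Solutions and Compactness for Repulsive
Schr\"odinger Systems with Critical Exponent and for Their Segregated Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{120mm}
\begin{center}{\bf Abstract}\end{center}
We consider the critical system
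\[
\begin{cases}-\Delta u=\mu_1u^{2^*-1}+\bb u^{\frac{2^*}{2}-1}v^{\frac{2^*}{2}},& x\in\RN,\\
-\Delta v=\mu_2v^{2^*-1}+\bb v^{\frac{2^*}{2}-1}u^{\frac{2^*}{2}},& x\in\RN,\\
u,v\ge0,\quad u,v\in D^{1,2}(\RN),\end{cases}
\]
with $\mu_1,\mu_2>0$ and $\bb<0$. Its Nehari level is not attained. We prove that a nontrivial solution of least energy nevertheless exists {\it for every $N\ge3$ and every $\bb<0$}. For $N=3,4$, solutions of bounded energy are compact up to translations and dilations, and their energies form a discrete set. We then study the scalar equation produced by phase separation. In particular we show that {\it the Yamabe equation $-\Delta u=|u|^{2^*-2}u$ in $\RN$ has a sign-changing solution of least energy} when $N\ge40$. The key point there is that, in any dimension, a sequence of solutions cannot split into fewer than seven standard bubbles.
\end{minipage}
\end{center}

\section{Introduction}

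The subject of this paper is the system
\begin{equation}\label{sys}
\begin{cases}-\Delta u=\mu_1u^{2p-1}+\bb u^{p-1}v^p,& x\in\RN,\\
-\Delta v=\mu_2v^{2p-1}+\bb v^{p-1}u^p,& x\in\RN,\\
u,v\ge0,\quad u,v\in D^{1,2}(\RN),\end{cases}
\end{equation}
where
\[
N\ge3,\qquad 2p=2^*=\frac{2N}{N-2},\qquad \mu_1,\mu_2>0 .
\]
Couplings of this form model mixtures of two Bose--Einstein condensates. System (\ref{sys}) is the limit problem responsible for the loss of compactness in the coupled Brezis--Nirenberg problem of Chen and Zou \cite{CZ4,CZ}. A solution is {\it nontrivial} if both components are nonzero, and {\it semi-trivial} if exactly one is nonzero. The energy of a solution is
\[
E(u,v)=\frac1N\int_{\RN}(|\nabla u|^2+|\nabla v|^2).
\]
As in \cite{CZ}, a {\it least energy solution} is a nontrivial solution that attains
\[
B_\bb:=\inf\{E(u,v):\ (u,v)\text{ is a nontrivial solution of (\ref{sys})}\}.
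\]

Put $\nu=\frac{N-2}{2}$. For $a=(\delta,\xi)\in\HH:=(0,\iy)\times\RN$ let
\[
U_a(x)=[N(N-2)]^{\nu/2}\Big(\frac{\delta}{\delta^2+|x-\xi|^2}\Big)^{\nu}
\]
be the standard bubble. By \cite{CGS}, the semi-trivial solutions are $(\mu_1^{-\nu/2}U_a,0)$ and $(0,\mu_2^{-\nu/2}U_a)$. Their energies are
\[
e_i=\frac1N\mu_i^{-\nu}S^{N/2},\qquad i=1,2,
\]
where $S$ is the best Sobolev constant.

For $N\ge5$ and $\bb>0$, Chen and Zou \cite[Theorem 1.6]{CZ} found a least energy solution that minimizes the energy on the Nehari manifold. For $\bb<0$ they showed that the infimum on this manifold equals $e_1+e_2$ and is not attained. Nontrivial solutions with $\bb<0$ were later constructed, using symmetry, by Guo, Li and Wei \cite{GLW} for $N=3$ and by Clapp and Pistoia \cite{CP} for $N\ge4$. These results do not decide whether $B_\bb$ is attained. No variational description of $B_\bb$ is available, and a minimizing sequence of solutions could break up into many semi-trivial bubbles, with the attraction inside each component balancing the repulsion between the components. Our first result rules this out.

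\begin{theorem}\label{th1}
Let $N\ge3$ and $\bb<0$. Then (\ref{sys}) has a least energy solution. More precisely, every sequence of nontrivial solutions whose energies tend to $B_\bb$ has a subsequence which, after translations and dilations, converges in $D^{1,2}\times D^{1,2}$ to a least energy solution.
\end{theorem}

In dimensions three and four, which include the cubic system, compactness holds at all energy levels.

\begin{theorem}\label{th2}
Let $N\in\{3,4\}$, $\bb<0$ and $M>0$. The set of nontrivial solutions of (\ref{sys}) with $E\le M$ is compact in $D^{1,2}\times D^{1,2}$ up to translations and dilations, and $E$ takes finitely many values on it.
\end{theorem}

\begin{remark}
(1) The energy bound in Theorem \ref{th2} cannot be dropped, since the solutions of \cite{GLW} have arbitrarily large energy.

(2) If $N\ge5$, then $p-1<1$ and the strong maximum principle does not apply to a single component. This is why (\ref{sys}) is posed for nonnegative solutions. The proof of Theorem \ref{th1} does not linearize the coupling, and it allows a component to vanish on open sets.
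\end{remark}

Next we turn to phase separation. On bounded domains of dimension $N\ge6$, the difference of the two components of a least energy solution converges, along a sequence $\bb\to-\iy$, to a sign-changing solution of a scalar equation \cite[Theorem 1.4]{CZ}. In the whole space the corresponding equation is
\begin{equation}\label{sc}
-\Delta u=\mu_1(u^+)^{2^*-1}-\mu_2(u^-)^{2^*-1},\qquad u\in D^{1,2}(\RN).
\end{equation}
For $\mu_1=\mu_2$ this is the Yamabe equation of the round sphere. Let $E(u)=\frac1N\int|\nabla u|^2$ and
\[
B_\iy:=\inf\{E(u):\ u\text{ is a sign-changing solution of (\ref{sc})}\}.
\]

Suppose for a moment that $\mu_1=\mu_2$. Sign-changing solutions were discovered by Ding \cite{D}, and other families are now known, see for instance \cite{DMPP}. Weth \cite{W} proved that $B_\iy>2e_1$. Clapp, Pistoia and Weth \cite{CPW} gave upper bounds, among them $B_\iy<10e_1$ for $N\ge7$. We refer to \cite{NP} for a recent account of low energy solutions. As far as we know, it has not been decided in any dimension whether $B_\iy$ is attained. We obtain the following answer. Replacing $u$ by $-u$, we may assume that $\mu_1\le\mu_2$.

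\begin{theorem}\label{th3}
Let $\mu_1\le\mu_2$. Assume that either
\begin{itemize}
\item[(1)] $N\ge40$, or
\item[(2)] $N\ge3$ and $\mu_2/\mu_1\ge\kappa_N$, where $\kappa_N$ is a constant depending only on $N$.
\end{itemize}
Then $B_\iy$ is attained and $B_\iy<2e_1+5e_2$. The sign-changing solutions of least energy form a compact set up to translations and dilations.

In particular, for $N\ge40$ the equation $-\Delta u=|u|^{2^*-2}u$ in $\RN$ has a least energy sign-changing solution, and its energy is less than $\frac7NS^{N/2}$.
\end{theorem}

For (\ref{sc}), attraction and repulsion between bubbles have the same order, and the problem becomes an algebraic one. Let $s>0$ and $k\ge2$. We say that distinct points $x_1,\dots,x_k$ of a Euclidean space, carrying charges $m_1,\dots,m_k\in\R\setminus\{0\}$, form an {\it $s$-balanced configuration} if
\begin{equation}\label{bal}
\sum_{j\ne i}\frac{m_j}{|x_i-x_j|^s}=0,\qquad
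\sum_{j\ne i}\frac{m_j(x_j-x_i)}{|x_i-x_j|^{s+2}}=0,\qquad i=1,\dots,k.
\end{equation}
We will see that a sequence of solutions of (\ref{sc}) which splits into standard bubbles produces such a configuration with $s=N-2$.

\begin{theorem}\label{th4}
For every $s>0$ and in every dimension, an $s$-balanced configuration has at least seven points, and at least two charges of each sign.
\end{theorem}

\begin{remark}
(1) For $s=1$, the nonexistence of balanced configurations is a form of a conjecture of Bahri and Xu \cite{BX}. Chen, Ge, Jia and Lu \cite{CGJL} proved it for $k\le5$ and for collinear points.

(2) Theorem \ref{th3} does not settle the case $\mu_1=\mu_2$, $3\le N\le39$. In that case our proof gives an alternative: either $B_\iy$ is attained, or $B_\iy=ke_1$ for an integer $k\ge7$ and there is an $(N-2)$-balanced configuration with at most $k$ points. In view of \cite{CPW}, for $N\ge7$ only configurations of seven, eight or nine points remain to be excluded.

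(3) Combining pointwise bounds with Pohozaev identities is a classical method in blow-up theory. See Druet, Hebey and Robert \cite{DHR}, and, for sign-changing solutions, Premoselli \cite{P} and Premoselli and V\'etois \cite{PV}. What is new here is the comparison of attraction with repulsion in Proposition \ref{prop}, Theorem \ref{th4}, and the energy estimate of Lemma \ref{test}.
\end{remark}

We write $\|\cdot\|_t$ for the norm of $L^t(\RN)$, and $C,c$ for positive constants independent of $n$. The notation $f\lesssim g$ means $f\le Cg$, and $f\asymp g$ means $f\lesssim g\lesssim f$. We put $r=2p-1=\frac{N+2}{N-2}$, and $G=(-\Delta)^{-1}$ denotes the Newtonian potential. We pass to subsequences freely and often omit the index $n$. Section 2 contains the proofs of Theorems \ref{th1} and \ref{th2}. Theorem \ref{th4} is proved in Section 3 by linear algebra and a rule of signs. In Section 4 we estimate $B_\iy$ and prove Theorem \ref{th3}.

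\section{Proof of Theorems \ref{th1} and \ref{th2}}

Both (\ref{sys}) and (\ref{sc}) have the form
\begin{equation}\label{gen}
-\Delta w=\nabla F(w),\qquad w\in D^{1,2}(\RN;\R^l),
\end{equation}
where $F\in C^1$ is positively homogeneous of degree $2p$. For (\ref{sys}),
\[
F(u,v)=\frac1{2p}\big(\mu_1|u|^{2p}+2\bb|u|^p|v|^p+\mu_2|v|^{2p}\big).
\]
We begin with facts that hold for (\ref{gen}) in general.

Equation (\ref{gen}) is invariant under the M\"obius group, which acts by Euclidean motions, dilations and Kelvin transforms. This group permutes the bubbles $U_a$, and acts on the parameter $a\in\HH$ as the isometry group of the hyperbolic distance $d$. The boundary of $\HH$ is $\partial\HH=\RN\cup\{\iy\}$. Let $o=(1,0)$. We call the M\"obius maps fixing $o$ {\it rotations}; they act transitively on $\partial\HH$. Define
\[
\e(a,b)=e^{-\nu d(a,b)},\qquad \eta_a=\e(a,o).
\]
The triangle inequality and the hyperbolic law of cosines give
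\begin{equation}\label{tri}
\e(a,b)\ge\eta_a\eta_b,\qquad \frac{\e(a,b)}{\eta_a\eta_b}\to\iy\ \text{ if $a,b$ tend to the same point of $\partial\HH$}.
\end{equation}

Under stereographic projection $U_o^{2p}dx$ is a multiple of the measure of $S^N$. Moreover $U_a/U_o=(\cosh d-\sinh d\cos\vartheta)^{-\nu}$, where $d=d(a,o)$ and $\vartheta$ is the angle from the direction of $a$. Hence
\begin{gather}
\label{int1}U_a\ge\eta_aU_o,\qquad \int U_a^rU_o=\int U_aU_o^r\asymp\eta_a,\\
\label{int2}\int U_a^pU_b^p\lesssim\e(a,b)^p\,(1+d(a,b)).
\end{gather}
The functions $U_a/\eta_a$ are uniformly integrable on bounded sets. If $a\to x\in\partial\HH$, they converge in $L^1_{loc}(\RN)$, and locally uniformly in $\RN\setminus\{x\}$, to a function $\Gamma_x$. This is a positive multiple of $|\cdot-x|^{2-N}$ if $x\in\RN$, and a positive constant if $x=\iy$.

By the Brezis--Kato argument \cite{BK}, applied to $w$ and to its Kelvin transform, each solution of (\ref{gen}) is $C^1$ and satisfies $|w|\le C_wU_o$ and $w=G(\nabla F(w))$.

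Let $w_n$ be nonzero solutions of bounded energy. We apply the profile decomposition of \cite{Ge}. Each profile is a weak limit of rescaled solutions, hence a solution. Nonzero solutions are bounded away from $0$ by the Sobolev inequality, so there are only finitely many profiles. As in \cite{St}, we obtain nonzero solutions $W_1,\dots,W_k$, $k\ge1$, and points $a_i=a_i^n=(\delta_i,\xi_i)\in\HH$ such that
\begin{equation}\label{dec}
\Big\|w_n-\sum_iW_i^n\Big\|_{2p}\to0,\quad d(a_i,a_j)\to\iy\ \ (i\ne j),\quad E(w_n)\to\sum_iE(W_i).
\end{equation}
Here $W_i^n=\delta_i^{-\nu}W_i((\cdot-\xi_i)/\delta_i)$. If $k=1$, the rescaled solutions converge to $W_1$ in $D^{1,2}$.

We write $U_i=U_{a_i}$ and $\eta_i=\eta_{a_i}$. Whenever M\"obius maps have been applied to the sequence, we assume that each $a_i$ converges in $\HH\cup\partial\HH$. We denote by $\Sigma$ the set of those limits which lie in $\partial\HH$.

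Estimates like the following are known for scalar equations on manifolds \cite{DHR,P}. In our setting conformal invariance gives a short proof.

\begin{lemma}\label{point}
Let $\UU=\sum_iU_i$ be the sum of a fixed number of bubbles, whose parameters may depend on $n$.
\begin{itemize}
\item[(1)] Suppose $0\le z_n\le C_nU_o$, $z_n\le CG(z_n^r)$ and $\|(z_n-C\UU)^+\|_{2p}\to0$. Then $z_n\lesssim\UU$ for large $n$.
\item[(2)] Suppose $|g_n|\lesssim\UU^r$ and $\|g_n\|_{2p/r}\to0$. Then $G|g_n|=o(\UU)$ uniformly in $\RN$.
\end{itemize}
\end{lemma}

\noindent{\bf Proof.} (1) Let $y_n=(z_n-C\UU)^+$. Then $y_n\le z_n\lesssim\UU+G(y_n^r)$. Since $\frac1r+\frac2N<1$, the Hardy--Littlewood--Sobolev and H\"older inequalities yield
\[
\|y_n\|_r\lesssim\|\UU\|_r+\|y_n\|_{2p}^{r-1}\|y_n\|_r .
\]
The last term is finite and can be absorbed, so $\int z_n^r\lesssim\sum_i\int U_i^r$. The Kelvin transform centered at any $x\in\RN$ preserves the constant $C$ and the norm $\|y_n\|_{2p}$. Applied to the transformed functions, the last estimate reads
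\[
\int\frac{z_n^r(y)}{|x-y|^{N-2}}\,dy\lesssim\sum_i\int\frac{U_i^r(y)}{|x-y|^{N-2}}\,dy\lesssim\UU(x).
\]

(2) We have $|g_n|\le\sum_i\min\{|g_n|,CU_i^r\}$. So it suffices to treat one bubble, and by invariance we may take it to be $U_o$. Then $g_n$ is bounded and tends to $0$ in $L^t$ for all $2p/r\le t<\iy$. Since $2p/r<N/2$, we get $G|g_n|\to0$ uniformly. The same is true after the Kelvin transform centered at $0$. Hence $G|g_n|=o(U_o)$.\hfill$\square$\\

Apply (1) to $|w_n|$, and then (2) to $\nabla F(w_n)-\sum_i\nabla F(W_i^n)$, which tends to $0$ in $L^{2p/r}$ by (\ref{dec}). This gives
\begin{equation}\label{exp}
w_n=\sum_iW_i^n+o\Big(\sum_iU_i\Big)\quad\text{uniformly in }\RN .
\end{equation}

Let $B$ be a ball with center $x_0$, and let $2B$ be the concentric ball of twice the radius. We let $Z$ stand for one of the operators
\[
Z=\partial_e\quad(\text{with }X=e\in\RN),\qquad Z=X\cdot\nabla+\nu\quad(\text{with }X=x-x_0).
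\]
We call them translation and dilation. If $F_1\in C^1$ is positively homogeneous of degree $2p$ and $w\in C^1$, then, because $2p\nu=N$,
\begin{equation}\label{poh}
\int_B\nabla F_1(w)\cdot Zw=\int_{\partial B}F_1(w)\,X\cdot\mathbf n .
\end{equation}
The kernel of $ZG$ is antisymmetric. For the dilation with $x_0=0$, it is a positive multiple of
\[
\mathcal K(x,y)=\frac{|y|^2-|x|^2}{|x-y|^N}.
\]
Consequently
\begin{equation}\label{anti}
\int g\,ZGg=0\quad\text{for every bounded $g$ with compact support.}
\end{equation}

\begin{lemma}\label{loc}
Let $-\Delta z_n=s_n$ in $2B$, with $s_n$ continuous and bounded in $L^1(2B)$, and $s_n\to0$ locally uniformly in $2B\setminus\{x_0\}$. Suppose $z_n\to m|\cdot-x_0|^{2-N}+h$ in $L^1(2B)$, with $h$ harmonic. Then
\[
\int_Bs_nZz_n\to c_N\,m\,Zh(x_0),\qquad c_N=(N-2)|S^{N-1}|.
\]
\end{lemma}

\noindent{\bf Proof.} The measures $s_n1_B$ converge weakly to $c_Nm\delta_{x_0}$. So $\tilde z_n=z_n-G(s_n1_B)$ tends to $h$ in $L^1(2B)$. Its Laplacian tends to $0$ locally uniformly in $2B$, whence $\tilde z_n\to h$ in $C^1(\overline B)$. By (\ref{anti}), $\int_Bs_nZz_n=\int_Bs_nZ\tilde z_n$.\hfill$\square$

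\begin{lemma}\label{balance}
Suppose that $\eta:=\max_i\eta_i\to0$ in (\ref{dec}). Then $w_n/\eta\to\sum_{x\in\Sigma}b_x\Gamma_x$ in $L^1_{loc}$ for some $b_x\in\R^l$. For each $x\in\Sigma\cap\RN$, the function $h_x=\sum_{y\ne x}b_y\Gamma_y$ satisfies
\[
b_x\cdot h_x(x)=0,\qquad b_x\cdot\partial_eh_x(x)=0\quad\text{for all }e\in\RN .
\]
\end{lemma}

\noindent{\bf Proof.} By (\ref{exp}), $|w_n|\lesssim\eta$ and $|\Delta w_n|\lesssim\eta^r$ locally in $\RN\setminus\Sigma$. So the limit of $w_n/\eta$ is harmonic there. It is bounded by $C\sum_{x\in\Sigma}\Gamma_x$, and therefore has the stated form. By (\ref{int1}), $\Delta w_n/\eta$ is bounded in $L^1_{loc}$. On a small ball centered at $x$, the right-hand side of (\ref{poh}) with $F_1=F$ is $O(\eta^{2p})=o(\eta^2)$. Now apply Lemma \ref{loc} to the components of $w_n/\eta$.\hfill$\square$\\

For the rest of this section let $\bb<0$. The Sobolev inequality then gives
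\begin{equation}\label{low}
\|u\|_{2p}\ge c,\quad\|v\|_{2p}\ge c\quad\text{for every nontrivial solution of (\ref{sys})}.
\end{equation}
Lemma \ref{balance} does not detect the interaction between bubbles of different components, since the corresponding vectors $b_x$ are orthogonal. The next proposition goes to the order at which this interaction appears.

\begin{proposition}\label{prop}
Let $(u_n,v_n)$ be nontrivial solutions of (\ref{sys}) with bounded energy. Then at least one of the profiles in (\ref{dec}) is nontrivial.
\end{proposition}

\noindent{\bf Proof.} Suppose that all profiles are semi-trivial. Let $I$ and $J$ index the bubbles of $u$ and of $v$ respectively. Both sets are nonempty by (\ref{low}). Put $\UU=\sum_IU_i$ and $\VV=\sum_JU_j$. After adjusting the points $a_i$, we have
\[
u=\mu_1^{-\nu/2}\UU+o(1),\qquad v=\mu_2^{-\nu/2}\VV+o(1)\quad\text{in }L^{2p}.
\]
Write $-\Delta u=s_u=\sg_u-\al_u$, where
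\[
\sg_u=\mu_1u^r,\qquad\al_u=|\bb|u^{p-1}v^p,
\]
and define $s_v,\sg_v,\al_v$ in the same way. Since $u\le G\sg_u$ and $v\le G\sg_v$, Lemma \ref{point} gives
\begin{equation}\label{pt}
\begin{gathered}
u\lesssim\UU,\qquad v\lesssim\VV,\qquad G\al_u+G\al_v=o(\UU+\VV),\\
G\sg_u=(\mu_1^{-\nu/2}+o(1))\UU,\qquad G\sg_v=(\mu_2^{-\nu/2}+o(1))\VV .
\end{gathered}
\end{equation}

Let $\e_s$ be the largest $\e(a_i,a_j)$ over pairs of distinct bubbles of the same component, with $\e_s=0$ if there is no such pair. Let $\e_d$ be the largest $\e(a_i,a_j)$ with $i\in I$ and $j\in J$, and put $\Lambda=|\log\e_d|\to\iy$.\\

{\bf Step 1.} We prove that
\begin{equation}\label{step1}
\e_d^p\Lambda\lesssim\e_s .
\end{equation}

Assume instead that $\e_s=o(\e_d^p\Lambda)$. By a M\"obius map, we place a pair $i\in I$, $j\in J$ realizing $\e_d$ at $a_i=(\delta,0)$ and $a_j=(1/\delta,0)$, with $\delta\to0$. Then $\eta:=\eta_i=\eta_j=\sqrt{\e_d}$. By (\ref{tri}), every other bubble satisfies $\eta_l\le\e_s/\eta$. Set
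\[
\theta:=\eta^r+\e_s/\eta=o(\eta^r\Lambda).
\]
Choose $\rho>0$ such that the annulus $A=\{\rho/2\le|x|\le2\rho\}$ does not meet $\Sigma$, and let $B=B(0,\rho)$. Then $|s_u|+|s_v|\lesssim\eta^r$ on $A$. For $g\ge0$ define
\[
g^{in}=\int_{|x|<\rho/2}g,\qquad g^{out}=\int_{|y|>2\rho}g\,|y|^{2-N}.
\]
From (\ref{int1}), (\ref{pt}) and $\int gU_o=\int U_o^rGg$ we get
\begin{equation}\label{mass}
\sg_u^{in}\asymp\sg_v^{out}\asymp\eta,\qquad\sg_u^{out}+\sg_v^{in}\lesssim\theta,\qquad\int(\al_u+\al_v)U_o=o(\eta).
\end{equation}

Identities (\ref{poh}) and (\ref{anti}) for the dilation give
\[
\int_B\int_{\RN\setminus B}\big(s_u(x)s_u(y)+s_v(x)s_v(y)\big)\mathcal K(x,y)\,dy\,dx=O(\eta^{r+1}).
\]
Since $0\le\mathcal K\le(|x|+|y|)|x-y|^{1-N}$ here, the pairs with $x\in A$ or $y\in A$ contribute $O(\eta^{r+1})$. For all other pairs $\mathcal K\asymp|y|^{2-N}$. Separating positive and negative terms, we find
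\[
\sg_u^{in}\al_u^{out}+\al_v^{in}\sg_v^{out}\lesssim
\sg_u^{in}\sg_u^{out}+\sg_v^{in}\sg_v^{out}+\al_u^{in}\al_u^{out}+\al_v^{in}\al_v^{out}+\eta^{r+1}.
\]
By (\ref{mass}), the two terms quadratic in $\al$ are absorbed on the left. Hence
\begin{equation}\label{up}
\al_u^{out}\lesssim\theta=o(\eta^r\Lambda).
\end{equation}

Fix $\tau>0$ small, and let $2\rho\le t\le\eta^{-\tau}$. On the sphere $|x|=t$, (\ref{pt}) shows that $G\sg_u\gtrsim\eta t^{2-N}$ and $G\sg_v\gtrsim\eta$. By Newton's theorem, (\ref{mass}) and (\ref{up}), the mean of $G\al_u$ over this sphere is at most
\[
Ct^{2-N}\int_{2B}\al_u+C\al_u^{out}=o(\eta t^{2-N}),
\]
and the mean of $G\al_v$ is $o(\eta)$. Both estimates are uniform in $t$. Therefore $u\gtrsim\eta t^{2-N}$ and $v\gtrsim\eta$ hold simultaneously on at least half of the sphere. Since $(N-2)p=N$, it follows that
\[
\al_u^{out}\gtrsim\eta^{2p-1}\int_{2\rho}^{\eta^{-\tau}}\frac{dt}{t}\gtrsim\eta^r\Lambda .
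\]
This contradicts (\ref{up}), and (\ref{step1}) is proved. In particular $\e_s>0$.\\

{\bf Step 2.} We rescale at a pair realizing $\e_s$.

By symmetry we may assume that this pair belongs to $I$. We move its hyperbolic midpoint to $o$. Any other bubble of $I$ is at least as far from $o$ as these two, by the triangle inequality. From now on let
\[
\eta:=\max_I\eta_i=\sqrt{\e_s},\qquad\zeta:=\max_J\eta_j=\eta_{j_0}\le1 .
\]
By (\ref{tri}), (\ref{int2}) and (\ref{step1}),
\begin{equation}\label{rel}
\eta\zeta\le\e_d,\qquad\eta_j\le\eta^2/\zeta\ \ (j\in J\setminus\{j_0\}),\qquad\int\UU^p\VV^p\lesssim\e_d^p\Lambda\lesssim\eta^2 .
\end{equation}
In particular $|\log\eta|\lesssim\Lambda$. By (\ref{pt}),
\[
G\sg_u/\eta\to\bar u=\sum_{x\in\mathcal P}\lambda_x\Gamma_x,\qquad\lambda_x>0 .
\]
Here $\mathcal P\subset\Sigma$ is the set of limits of those $a_i$, $i\in I$, for which $\eta_i\asymp\eta$. It contains at least two points.

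If $\zeta\lesssim\eta$, then Lemma \ref{balance} applies. The limit of $u/\eta$ is $\bar u$, and all $b_x$ have nonnegative components. At a finite point $x\in\mathcal P$ this gives $b_x\cdot h_x(x)>0$, which is impossible. So $\zeta/\eta\to\iy$.

We claim that still $u/\eta\to\bar u$ in $L^1_{loc}$. To check this we may rotate so that $\iy\notin\Sigma$. Locally outside $\Sigma$ we have $|s_u|\lesssim\eta^r+(\eta\zeta)^p/\eta=o(\eta)$. Thus the limit of $u/\eta$ is harmonic outside $\Sigma$ and lies between $0$ and $\bar u$. It is therefore a combination of the $\Gamma_x$ with $x\in\mathcal P$. By (\ref{rel}), $\int\al_u\UU\lesssim\eta^2$. In view of (\ref{int1}), $\al_u/\eta$ is bounded in $L^1_{loc}$. If $x\in\mathcal P$ and $t>0$ is small, then $\UU\gtrsim\eta t^{2-N}$ on $B(x,t)$ for large $n$, so
\[
\limsup_{n\to\iy}\frac1\eta\int_{B(x,t)}\al_u\lesssim t^{N-2}.
\]
Hence $\al_u$ does not change the coefficient of $\Gamma_x$, and the claim follows.\\

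{\bf Step 3.} We derive a Pohozaev identity at order $\eta^2$.

The self-interaction of $v$ may be much larger than $\eta^2$, so we remove it by a truncation. Let $x_0\in\mathcal P\cap\RN$ be a point which is not the limit of $a_{j_0}$. Let $B$ be a ball centered at $x_0$ with $\overline{2B}\cap\Sigma=\{x_0\}$. Put $h=\bar u-\lambda_{x_0}\Gamma_{x_0}$ and $\VV'=\VV-U_{j_0}$.

Take $T=K\zeta$ with $K$ large and fixed, so that $v\le T/2+C\VV'$ on $\overline B$. By (\ref{rel}), $\VV'=o(\zeta)$ on $\partial B$, and so $v<T$ there. On $B\cap\{v>T\}$ we have $v\lesssim\VV'$. Define $g=\mu_2(v^r-T^r)^+1_B$. Then
\begin{equation}\label{g}
\int g\lesssim\eta^2/\zeta,\qquad|B\cap\{v>T\}|\lesssim\eta^2/\zeta^2\to0,\qquad\int_B(v-T)^+=o(\eta^2/\zeta).
\end{equation}
The last estimate uses the uniform integrability of $\zeta\VV'/\eta^2$.

Integrating by parts, $\int gZv=0$ for a translation. For the dilation,
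\[
\int gZv=\mu_2(N-\nu)T^r\int_B(v-T)^+=o(\eta^2).
\]
We add this to (\ref{poh}) with $F_1=F-\frac{\mu_2}{2p}|v|^{2p}$, whose boundary term is $O(\eta^{2p}+(\eta\zeta)^p)=o(\eta^2)$. The result is
\[
\int_Bs_uZu+\int_B(g-\al_v)Zv=o(\eta^2).
\]
Let $\tilde v=v-G((g-\al_v)1_B)$. By Lemma \ref{loc}, Step 2 and (\ref{anti}), there is $c_0>0$ such that
\begin{equation}\label{key}
c_0\eta^2Zh(x_0)+\int_B(g-\al_v)Z\tilde v=o(\eta^2).
\end{equation}

For $M\ge1$, we split $B$ according to whether $\VV\ge M\zeta$ or not. By (\ref{rel}), and (\ref{int2}) with $b=o$,
\begin{equation}\label{av}
\zeta\int_B\al_v\lesssim\frac1M\int\UU^p\VV^p+M^{p-1}\zeta^p\int_B\UU^p
\lesssim\frac{\eta^2}M+M^{p-1}(\eta\zeta)^p|\log\eta| .
\end{equation}
Taking $M=1$ and using (\ref{rel}) and (\ref{g}), we obtain
\begin{equation}\label{tot}
\int_B|g-\al_v|\lesssim\eta^2/\zeta=o(\zeta).
\end{equation}

By (\ref{exp}) and (\ref{tot}), $\tilde v/\zeta$ converges in $L^1(2B)$ to $\bar v:=\lim\mu_2^{-\nu/2}U_{j_0}/\zeta$, which is smooth and positive in $2B$. Also $-\Delta\tilde v=\mu_2\min\{v,T\}^r$ in $B$ and $-\Delta\tilde v=s_v$ in $2B\setminus B$. Thus $|\Delta\tilde v|\lesssim\zeta^r\le\zeta$ in $2B$, and
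\begin{equation}\label{c1}
\tilde v/\zeta\to\bar v\quad\text{in }C^1(\overline B).
\end{equation}

{\bf Step 4.} We reach a contradiction in each of the two possible cases.\\

{\bf Case 1.} $(\eta\zeta)^p|\log\eta|=o(\eta^2)$. This is always so if $N=3$, since then $p=3$.

As $\mathcal P$ has at least two points, after a rotation there is a point $x_0$ as in Step 3. Let $Z$ be the dilation, and take $B$ so small that $Z\bar v>0$ on $\overline B$. By (\ref{c1}), $0\le Z\tilde v\lesssim\zeta$ in $B$. Since $g\ge0$, (\ref{key}) gives
\[
c_0\nu h(x_0)\eta^2\le C\zeta\int_B\al_v+o(\eta^2).
\]
The right-hand side is $o(\eta^2)$, because $M$ is arbitrary in (\ref{av}). But $h(x_0)>0$, a contradiction.\\

{\bf Case 2.} $(\eta\zeta)^p|\log\eta|\gtrsim\eta^2$.

Now $N\ge4$, that is, $p\le2$. From (\ref{rel}) we deduce
\[
\zeta\le\e_d/\eta\lesssim\e_d^{1-p/2}\Lambda^{-1/2}\to0,\qquad\eta\zeta\gtrsim\e_d .
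\]
So $a_{j_0}$ tends to a point of $\partial\HH$, and by (\ref{tri}) this point is not in $\mathcal P$. We rotate it to $\iy$. Then $\mathcal P\subset\RN$ and $\bar v$ is constant.

Let $x_0$ be an extreme point of the convex hull of $\mathcal P$. Choose $e$ with $e\cdot(x-x_0)>0$ for all $x\in\mathcal P\setminus\{x_0\}$. Then $\partial_eh(x_0)>0$. However, (\ref{tot}) and (\ref{c1}) show that $\int_B(g-\al_v)\partial_e\tilde v=o(\eta^2)$. This contradicts (\ref{key}).\hfill$\square$\\

We identify $D^{1,2}(\RN)$ with $H^1(S^N)$ by stereographic projection. Let $H_*$ be the subspace of functions invariant under $O(2)\times O(N-1)$, acting on $S^N\subset\R^2\times\R^{N-1}$. By \cite{D}, $H_*$ is compactly embedded in $L^{2p}$.\\

\noindent{\bf Proof of Theorem \ref{th1}.} We first recall why nontrivial solutions exist (compare \cite{CP}). Minimize $\int(|\nabla u|^2+|\nabla v|^2)$ over the pairs $u,v\in H_*\setminus\{0\}$ such that
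\[
\int|\nabla u|^2\le\int(\mu_1|u|^{2p}+\bb|uv|^p),\qquad\int|\nabla v|^2\le\int(\mu_2|v|^{2p}+\bb|uv|^p).
\]
This set contains pairs with disjoint supports, and its elements satisfy the bounds in (\ref{low}). By the compact embedding it is weakly sequentially closed. So there is a minimizer, which we may take nonnegative.

Both constraints are equalities at the minimizer. Otherwise we could slightly shrink the corresponding component, which only helps the other constraint as $\bb<0$. The Jacobian of the two constraints with respect to the scalings $(tu,sv)$ is strictly diagonally dominant. Hence the Lagrange multipliers of the action functional vanish, as in \cite[Lemma 2.5]{CZ}. By symmetric criticality, the minimizer solves (\ref{sys}). Thus $B_\bb<\iy$.

Now take nontrivial solutions with energies tending to $B_\bb$. By Proposition \ref{prop}, one of the profiles is nontrivial, so its energy is at least $B_\bb$. By the energy identity in (\ref{dec}), it is the only profile and its energy equals $B_\bb$.\hfill$\square$\\

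\noindent{\bf Proof of Theorem \ref{th2}.} Here $p\ge2$. The strong maximum principle, applied to a nontrivial solution and to its Kelvin transform, shows that both components are bounded below by a positive multiple of $U_o$.

Take nontrivial solutions with $E\le M$. By Proposition \ref{prop} we may assume that $W_1$ is nontrivial. Suppose that $k\ge2$. Let $a_2$ be the point nearest to $a_1$, and move the midpoint of $a_1$ and $a_2$ to $o$. Then $\eta_1=\eta_2=\max_i\eta_i\to0$, and $a_1,a_2$ tend to distinct points $x_1,x_2\in\partial\HH$. After a rotation, $x_1\in\RN$.

In Lemma \ref{balance} all $b_x$ have nonnegative components. By (\ref{exp}), both components of $b_{x_1}$ are positive and $b_{x_2}\ne0$. Hence $b_{x_1}\cdot h_{x_1}(x_1)>0$, a contradiction. So $k=1$, which proves compactness.

By (\ref{exp}), the rescaled solutions converge to $W_1$ uniformly when viewed on $S^N$, and therefore in $C^{2,\gamma}(S^N)$. For $N=3,4$ the function $F$ is a polynomial on the positive quadrant. The \L ojasiewicz--Simon inequality \cite{Si} implies that all solutions in a $C^{2,\gamma}$ neighborhood of $W_1$ have the same energy. Thus there is no sequence of nontrivial solutions with $E\le M$ and pairwise distinct energies.\hfill$\square$

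\section{Proof of Theorem \ref{th4}}

The first lemma will handle points on a circle. Such Pfaffians also occur in the study of collinear central configurations \cite{AM}. We include the short proof.

\begin{lemma}\label{pf}
Let $\al\ge1$, $k\in\{4,6\}$ and $x_1<\dots<x_k$. The antisymmetric matrix with entries $C_{ij}=(x_j-x_i)^{-\al}$ for $i<j$ is invertible.
\end{lemma}

\noindent{\bf Proof.} The Pfaffian is a sum over perfect matchings. A matching contributes its weight $\prod C_{ij}>0$, with the sign $(-1)^{\text{number of crossings}}$. For $i<j<l<m$ we have Ptolemy's identity
\[
(x_l-x_i)(x_m-x_j)=(x_j-x_i)(x_m-x_l)+(x_m-x_i)(x_l-x_j).
\]
So $C_{il}C_{jm}$ is smaller than each of $C_{ij}C_{lm}$ and $C_{im}C_{jl}$. By the arithmetic-geometric mean inequality, it is also at most a quarter of their sum. This settles $k=4$.

For $k=6$ there are $5,6,3,1$ matchings with $0,1,2,3$ crossings. Resolving a single crossing in its two ways gives two noncrossing matchings, and each noncrossing matching arises in this way at most three times. Hence the matchings with one crossing have at most $3/4$ of the total weight of those with none. Finally, $\{14,25,36\}$ has smaller weight than $\{15,24,36\}$, which has two crossings. The Pfaffian is therefore positive.\hfill$\square$\\

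The second lemma uses the variation diminishing argument familiar from the theory of totally positive kernels \cite{K}.

\begin{lemma}\label{rank}
Let $k\ge4$ and $\al>0$. Let $K$ be a real symmetric $k\times k$ matrix of rank at most $2$ with positive off-diagonal entries. Define $D_{ij}=K_{ij}^{-\al}$ for $i\ne j$, and $D_{ii}=0$. Then $\dim\ker D<\operatorname{rank}K$.
\end{lemma}

\noindent{\bf Proof.} If $K$ has rank one, then $K_{ij}=g_ig_j$ for $i\ne j$, with all $g_i>0$. So $D$ is diagonally congruent to the matrix with zero diagonal and all other entries $1$, which is invertible.

Let $K$ have rank two. Write $K_{ij}=Q(h_i,h_j)$, with $h_i\in\R^2$ and $Q$ a nondegenerate symmetric bilinear form. No convex combination of at most three of the $h_i$ vanishes, as we see by pairing it with a fourth. By Carath\'eodory's theorem, the $h_i$ lie in an open half-plane. After a change of basis, a positive diagonal congruence and a reordering,
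\[
h_i=(1,t_i),\quad t_1\le\dots\le t_k,\quad K_{ij}=b(t_i,t_j),\quad b(t,t'):=Q((1,t),(1,t')).
\]

Suppose that $\dim\ker D\ge2$. Then there is $\gamma\in\ker D\setminus\{0\}$ with $\gamma_1=0$. If $t_i=t_j$, subtracting rows $i$ and $j$ of $D\gamma=0$ gives $\gamma_i=\gamma_j$. In particular $t_j>t_1$ whenever $\gamma_j\ne0$. Let $\omega$ be the number of sign changes of $(\gamma_1,\dots,\gamma_k)$, zeros being omitted. Consider
\[
\Psi(t)=\sum_{\gamma_j\ne0}\gamma_j\,b(t,t_j)^{-\al}
\]
on the open interval $\mathcal I$ where all the affine functions $b(\cdot,t_j)$ in this sum are positive. Then $t_1\in\mathcal I$, and the first row of $D\gamma=0$ says that $\Psi(t_1)=0$.

Let $\gamma_i\ne0$. If $b(t_i,t_i)>0$, then $t_i\in\mathcal I$, and row $i$ gives $\Psi(t_i)=\gamma_ib(t_i,t_i)^{-\al}$. This applies to every such $i<k$, because $b(t_i,t_i)$ lies between $b(t_1,t_i)$ and $b(t_k,t_i)$. If $i=k$ and $b(t_k,t_k)\le0$, then the right endpoint of $\mathcal I$ lies in $(t_{k-1},t_k]$. Only $b(\cdot,t_k)$ vanishes there, so $\Psi$ has the sign of $\gamma_k$ near that endpoint. In all cases $\Psi$ has at least $\omega$ zeros to the right of $t_1$. Hence it has at least $\omega+1$ zeros in $\mathcal I$.

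On the other hand, a sum of this form has at most $\omega$ zeros in $\mathcal I$. We prove this by induction on $\omega$, for all $\al>0$ at once. The case $\omega=0$ is clear. Otherwise choose $t_*$ strictly between two consecutive nodes of the sum at which the coefficients change sign. Then $b(\cdot,t_*)>0$ on $\mathcal I$, and
\[
\frac{d}{dt}\big(b(t,t_*)^\al\Psi(t)\big)=\al\det Q\;b(t,t_*)^{\al-1}\sum_{\gamma_j\ne0}\gamma_j(t_*-t_j)\,b(t,t_j)^{-\al-1}.
\]
The new coefficients have $\omega-1$ sign changes, and Rolle's theorem completes the induction. This contradiction proves the lemma.\hfill$\square$\\

\noindent{\bf Proof of Theorem \ref{th4}.} By the first equation in (\ref{bal}), both signs are still present after any one point is removed. So each sign occurs at least twice, and $k\ge4$. Suppose that $k\le6$.

Put $P_i=(1,x_i,|x_i|^2)$ and $K_{ij}=|x_i-x_j|^{-s-2}$ for $i\ne j$. As linear functions of $(1,x,|x|^2)$, the components of $x-x_i$ together with $|x-x_i|^2$ span the annihilator of $P_i$. So (\ref{bal}) is equivalent to
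\begin{equation}\label{lift}
\sum_{j\ne i}K_{ij}m_jP_j\in\R P_i,\qquad i=1,\dots,k.
\end{equation}
This form shows that an inversion $x\mapsto x/|x|^2$, centered away from the points, preserves balance if $m_i$ is replaced by $m_i|x_i|^{-s}$. Let $\varrho$ be the dimension of the span of the $P_i$. Any three of them are independent, so $\varrho\ge3$.\\

{\bf Case 1.} $\varrho=3$.

The points lie on a circle or a line. After an inversion we may assume that they are real numbers $x_1<\dots<x_k$. Let $C$ be the antisymmetric matrix with $C_{ij}=(x_j-x_i)^{-s-1}$ for $i<j$. By (\ref{bal}), its kernel contains the independent vectors $(m_j)$ and $(m_jx_j)$. But Lemma \ref{pf} shows that $\dim\ker C\le1$; for $k=5$ we apply it to a principal $4\times4$ submatrix. This is a contradiction.\\

{\bf Case 2.} $\varrho\ge4$.

By (\ref{lift}) we can choose the diagonal entries $K_{ii}$ so that $\sum_jK_{ij}m_jP_j=0$ for all $i$. Then $\operatorname{rank}K\le k-\varrho\le2$. The number $D_{ij}=|x_i-x_j|^2$ is a bilinear function of $(P_i,P_j)$, so $\operatorname{rank}D\le\varrho$. Thus
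\[
\dim\ker D\ge k-\varrho\ge\operatorname{rank}K .
\]
This contradicts Lemma \ref{rank} with $\al=2/(s+2)$.\hfill$\square$

\section{Proof of Theorem \ref{th3}}

In this section $\mu_1\le\mu_2$, so that $e_1\ge e_2$.

\begin{lemma}\label{thr}
Let $N\ge3$, and let $u_n$ be sign-changing solutions of (\ref{sc}) with $E(u_n)\to B_\iy$. Then one of the following holds.
\begin{itemize}
\item[(1)] After translations and dilations, a subsequence converges in $D^{1,2}$ to a sign-changing solution.
\item[(2)] $B_\iy=k_1e_1+k_2e_2$ with integers $k_1,k_2\ge2$, $k_1+k_2\ge7$, and there is an $(N-2)$-balanced configuration with at most $k_1+k_2$ points.
\end{itemize}
In particular, (1) holds if $B_\iy<2e_1+5e_2$.
\end{lemma}

\noindent{\bf Proof.} If a profile in (\ref{dec}) changes sign, then its energy is at least $B_\iy$. So it is the only profile, and (1) holds.

Otherwise, by \cite{CGS}, we may write $W_i^n=c_iU_i$, where $c_i=\mu_1^{-\nu/2}$ for $k_1$ indices and $c_i=-\mu_2^{-\nu/2}$ for the other $k_2$. Then $B_\iy=k_1e_1+k_2e_2$. Since $\|u_n^\pm\|_{2p}\ge c$, both signs occur.

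Move the midpoint of a closest pair among the $a_i$ to $o$, and rotate so that $\iy\notin\Sigma$. Then $\eta=\max_i\eta_i\to0$, and the maximum is attained by both members of the pair. Let $I_0$ be the set of indices with $\lambda_i:=\lim\eta_i/\eta>0$, and let $x_i=\lim a_i$. Since $\e(a_i,a_j)\le\eta^2$ for $i\ne j$, (\ref{tri}) shows that the points $x_i$, $i\in I_0$, are distinct. By (\ref{exp}),
\[
u_n/\eta\to\sum_{i\in I_0}c_i\lambda_i\Gamma_{x_i}=\sum_{i\in I_0}m_i|\cdot-x_i|^{2-N},
\]
where $m_i$ has the sign of $c_i$. Lemma \ref{balance} says precisely that this configuration is $(N-2)$-balanced. Now (2) follows from Theorem \ref{th4}.

Finally, (2) and $e_1\ge e_2$ imply $B_\iy\ge2e_1+5e_2$.\hfill$\square$\\

It remains to bound $B_\iy$ from above. Let $d\varsigma$ be the probability measure of the round sphere $S^N$, and let $c_*=\nu(\nu+1)$. For $u\in H^1(S^N)\setminus\{0\}$ set
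\[
R(u)=\Big(\frac1{c_*}\int_{S^N}(|\nabla u|^2+c_*u^2)\,d\varsigma\Big)^{N/2}\Big(\int_{S^N}|u|^{2p}\,d\varsigma\Big)^{-\nu}.
\]
Constants correspond to multiples of $U_o$, and $R(1)=1$. So if $u\ge0$, the maximum of the action functional of (\ref{sc}) on the ray through $u$ is $R(u)e_1$. On the ray through $-u$ it is $R(u)e_2$.

By the compact embedding, the action attains its infimum on the nodal Nehari set of $H_*$. The minimizer is a critical point in $H_*$ by the usual deformation argument; see \cite{CCN} or \cite[Lemma 5.2]{CZ}. By symmetric criticality it is a sign-changing solution of (\ref{sc}). Therefore
\begin{equation}\label{ub}
B_\iy\le R(u_1)e_1+R(u_2)e_2
\end{equation}
for all nonnegative $u_1,u_2\in H_*\setminus\{0\}$ with $u_1u_2=0$.

\begin{lemma}\label{test}
If $N\ge40$, there are such functions with $R(u_1)<1.7$ and $R(u_2)<5.3$.
\end{lemma}

\noindent{\bf Proof.} For $(\xi',\xi'')\in S^N\subset\R^2\times\R^{N-1}$ let $x=1/|\xi''|\in[1,\iy]$. Under $d\varsigma$ this function has density $(N-1)x^{-N}$, and $|\nabla x|^2=x^2(x^2-1)$. Let $u=x^\nu\vp(x)$, where $\vp\ge0$ is Lipschitz with bounded support. An integration by parts gives
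\begin{gather*}
\int_{S^N}u^{2p}\,d\varsigma=(N-1)\int_1^\iy\vp^{2p}\,dx,\\
\int_{S^N}(|\nabla u|^2+c_*u^2)\,d\varsigma=(N-1)\int_1^\iy\big((x^2-1)\vp_x^2+\nu(\nu-1)\vp^2\big)\,dx .
\end{gather*}
Put $L=N-2$ and $x=1+y/L$. Define
\[
f=\frac{\vp^2}{\int\vp^2dy},\qquad\mathcal H=-\int f\log f\,dy,\qquad
\kappa=\frac{\int(4y+2y^2/L)\vp_y^2\,dy}{\int\vp^2\,dy}.
\]
Then
\[
R(u)=\Big(1+\frac1L\Big)\Big(1-\frac{2(2-\kappa)}N\Big)^{N/2}\Big(\int f^{1+1/\nu}dy\Big)^{-\nu}.
\]
By Jensen's inequality the last factor is at most $e^{\mathcal H}$. Since $\log(1-t)\le-t-\frac12(t^+)^2$ for $t<1$, we conclude that
\begin{equation}\label{R}
\log R(u)\le\frac1L+\mathcal H+\kappa-2-\frac{((2-\kappa)^+)^2}{N}.
\end{equation}

For $u_1$ take $\vp=((1-y/3)^+)^{3/2}$. Then $\kappa=2+\frac3{2L}$ and $\mathcal H=\frac34+\log\frac34$. As $L\ge38$,
\[
\log R(u_1)\le0.4624+\frac{2.5}L<0.529<\log1.7 .
\]

For $u_2$ write $y=3+60z$. Take $\vp=z(1-z)^8$ for $0\le z\le1$, and $\vp=0$ otherwise. Evaluating Beta integrals, we find $\int_0^1\vp^2dz=1/2907$ and
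\[
2907\int_0^1z^j\vp_z^2\,dz=91.2,\quad5.7,\quad1.2\qquad\text{for }j=0,1,2 .
\]
Hence $\kappa=0.684+3.996/L<0.79$. The entropy of the Beta$(3,17)$ distribution gives
\[
\mathcal H=\log\frac{60}{2907}+2\sum_{j=3}^{19}\frac1j+16\sum_{j=17}^{19}\frac1j<2.8872 .
\]
Since $L/N\ge0.95$, (\ref{R}) yields
\[
\log R(u_2)\le1.5712+\frac{4.996}L-\frac{1.21^2}N\le1.5712+\frac{3.61}L\le1.6662<\log5.3 .
\]
The functions $u_1$ and $u_2$ are supported in $\{y\le3\}$ and $\{y\ge3\}$, so $u_1u_2=0$.\hfill$\square$\\

\noindent{\bf Proof of Theorem \ref{th3}.} By Lemma \ref{thr} it is enough to show that $B_\iy<2e_1+5e_2$. If $N\ge40$, then (\ref{ub}), Lemma \ref{test} and $e_1\ge e_2$ give
\[
B_\iy<1.7e_1+5.3e_2\le2e_1+5e_2 .
\]

Now let $N\ge3$ be arbitrary. The circle $\{\xi''=0\}$ has codimension $N-1\ge2$ in $S^N$, and so it has zero capacity. Thus the constant $1$ is a limit in $H_*$ of nonnegative functions vanishing near this circle. Fix such a function $u_1$ with $R(u_1)<2$. Fix also a nonnegative $u_2\in H_*\setminus\{0\}$ supported where $u_1=0$. These choices depend only on $N$. Since $e_2/e_1=(\mu_1/\mu_2)^\nu$, estimate (\ref{ub}) gives $B_\iy<2e_1$ as soon as $\mu_2/\mu_1\ge\kappa_N$, for a suitable $\kappa_N$.\hfill$\square$

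\end{document}
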